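\documentclass[leqno,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,bm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assu}[thm]{Assumption}
\newcommand{\R}{{\rm R}}
\newcommand{\W}{{\rm W}}
\newcommand{\la}[1]{\langle #1\rangle}
\newcommand{\tO}{\tilde O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{center}
\bf\Large Strange Attractors for the Flow down an Inclined Plane
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the three-dimensional free-surface Navier--Stokes equations for a liquid film that runs down a plane under gravity and surface tension. Thin film models predict that the waves on an unstable film can become chaotic. We prove this for the full equations. Let the Reynolds number lie between its critical value and $\pi\sqrt6$, and let the Weber number be large. Then, for a set of spatial periods of positive measure, the flow has a strange attractor carrying an SRB measure with a positive Lyapunov exponent. For other periods, infinitely many stable time-periodic waves coexist. On a vertical wall the Reynolds number may be arbitrarily small. The proof uses no computer assistance.
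\end{abstract}

\section{Introduction}
A layer of viscous incompressible liquid runs down a plane inclined at an angle $\alpha\in(0,\pi/2]$. Let $x=(x_1,x_2)$ be the streamwise and spanwise coordinates and $y$ the normal coordinate. We measure lengths by the mean thickness and velocities by the surface velocity of the flat film. The liquid occupies $\Omega(t)=\{0<y<1+\eta(x,t)\}$, with free surface $\Gamma(t)$ and bottom $\Sigma$, and obeys
\begin{equation}\label{ns}
\left\{
\begin{array}{ll}
\R(u_t+u\cdot\nabla u)-\Delta u+\nabla P=2e_1-ge_3,\quad \nabla\cdot u=0&\mbox{in }\Omega(t),\\[1mm]
(2Du-PI)n=\sigma\,\nabla_x\cdot\Big(\dfrac{\nabla_x\eta}{\sqrt{1+|\nabla_x\eta|^2}}\Big)n,\quad \eta_t=u\cdot n&\mbox{on }\Gamma(t),\\[3mm]
u=0&\mbox{on }\Sigma .
\end{array}\right.
\end{equation}
Here $Du$ is the symmetric part of $\nabla u$, $n=(-\nabla_x\eta,1)$, $g=2\cot\alpha$, and $\sigma=2\W/\sin\alpha$. The Reynolds number $\R$ and the Weber number $\W$ are normalized as in \cite{UI}. We consider flows that are invariant under the two translations
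\begin{equation}\label{per}
x\mapsto x+(l_1,\pm l_2),
\end{equation}
and for which $\eta$ has mean zero. The Nusselt solution is $\eta=0$, $u=\bar ue_1$, with $\bar u=2y-y^2$.

Benjamin \cite{Benjamin} and Yih \cite{Yih} found that long waves grow when $\R>\R_c=\frac54\cot\alpha$. In this regime Benney's expansion \cite{Benney} leads formally to equations of Kuramoto--Sivashinsky type \cite{SM,TK}. Their irregular solutions are the usual explanation of the disordered waves seen on falling films; see \cite{LC} for recent computations. In the language of Ruelle and Takens \cite{RT}, the question behind these models is whether \eqref{ns} has a strange attractor.

The rigorous theory of \eqref{ns} concerns much simpler motions. Stability of the flat film was proved by Nishida, Teramoto, and Win \cite{NTW} and by Uecker \cite{Uecker}. Using the estimates of \cite{USI}, Ueno and Iguchi \cite{UI} justified approximations of Burgers type for $\R\ll\R_c$. They pointed out that the lack of estimates uniform in the aspect ratio is the obstacle in the unstable regime. Yu \cite{Yu} justified the long-wave limit for large capillary films without gravity, which again relax to the flat state. As for nontrivial waves, Hopf bifurcation was studied by Nishida, Teramoto, and Yoshihara \cite{NTY}, bores were constructed by Stevenson and Tice \cite{ST}, and global branches of roll waves by Abraham and Wheeler \cite{AW}. Chaotic solutions of the Navier--Stokes equations on tori, with suitable body forces, were recently obtained in \cite{chaotic}. In \eqref{ns} there is no force to choose.

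In this paper we prove that \eqref{ns} has strange attractors. The mechanism is the interaction of a weakly growing two-dimensional wave with two damped oblique waves of twice its streamwise wavelength. This is the geometry of the herringbone patterns observed by Liu, Schneider, and Gollub \cite{LSG}. The proof has two parts.

First, we establish estimates for $\R>\R_c$ with explicit dependence on the aspect ratio. They yield an attracting six-dimensional manifold on which the flow is close, with derivatives, to the three-wave system of Vyshkind and Rabinovich \cite{VR} and Wersinger, Finn, and Ott \cite{WFO}. Second, we prove that this system unfolds a quadratic homoclinic tangency. Its chaotic behavior is well documented numerically \cite{WFO,GO}, and the idea of reducing it to an interval map at small growth rate is due, on a formal level, to Hughes and Proctor \cite{HP}. We justify such a reduction with two derivatives, including at the turning point. The conclusions then follow from known theorems on homoclinic tangencies.

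Section 2 fixes the domain and states the theorem. Section 3 treats the long-wave spectrum and introduces the three-wave system. The uniform estimates are proved in Section 4, and the reduction with its error estimate in Section 5. Section 6 constructs the tangency and completes the proof.

\bigskip\noindent
{\bf Notation}. Let $\mathbb T^2$ be the torus defined by \eqref{per}, $\Omega=\mathbb T^2\times(0,1)$, and $\Gamma=\mathbb T^2\times\{1\}$. Integrals over $\mathbb T^2$ are normalized by its area. Wave vectors are denoted by $\xi$, and $k=|\xi|$, $\la s=1+|s|$. A hat denotes the Fourier coefficient in $x$, and also the Fourier transform in $t$ when the variable $\tau$ is present. The norm and inner product of $L^2(0,1)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. For a vector $w$ we put $w_h=(w_1,w_2)$. In Sections 3--5, the constants in $\lesssim$ and $O(\cdot)$ do not depend on the small parameter $\delta=\sigma^{-1/2}$ or on frequencies.

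\section{Main results}
We use coordinates moving with speed $2$ in the $x_1$ direction, and flatten the domain in the manner of Beale \cite{Beale}. Put
\[
\hat\theta=ye^{-k(1-y)}\hat\eta,\quad \Theta(x,y)=(x,y+\theta),\quad J=1+\theta_y,\quad \mathsf M=J^{-1}\nabla\Theta ,
\]
and define $v$ and $w$ by
\begin{equation}\label{vw}
\tilde u:=u\circ\Theta=\mathsf Mv,\qquad v=\big(\bar u+(\theta\bar u)_y\big)e_1-\partial_1(\theta\bar u)e_3+w .
\end{equation}
Then $w$ is solenoidal and vanishes on $\Sigma$, and the kinematic condition becomes the linear equation
\begin{equation}\label{kin}
\eta_t-\partial_1\eta=w_3\quad\mbox{on }\Gamma .
\end{equation}
The remaining equations of \eqref{ns} say that, for every solenoidal $\psi$ vanishing on $\Sigma$,
\begin{align}
&\R\int_\Omega\big\{J(\partial_t-2\partial_1)\tilde u-(\theta_t-2\partial_1\theta)\tilde u_y+v\cdot\nabla\tilde u\big\}\cdot\mathsf M\psi
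+2\int_\Omega JD^\theta\tilde u:D^\theta(\mathsf M\psi)\label{weak}\\
&\qquad-2\int_\Omega\psi_1+\int_\Gamma\Big(g\eta\psi_3+\sigma\frac{\nabla_x\eta\cdot\nabla_x\psi_3}{\sqrt{1+|\nabla_x\eta|^2}}\Big)=0,\notag
\end{align}
where $D^\theta f$ is the symmetric part of $\nabla f(\nabla\Theta)^{-1}$. To first order, \eqref{vw} reads $\tilde u=\bar u(y+\theta)e_1+w$, so $w$ is the Eulerian perturbation. Hence the linear part of \eqref{weak} in $U=(\eta,w)$ is the usual linearization
\begin{align*}
(LU)(\psi)={}&\R\int_\Omega\big(w_t+(\bar u-2)\partial_1w+\bar u'w_3e_1\big)\cdot\psi+2\int_\Omega Dw:D\psi\\
&+\int_\Gamma\big((g\eta-\sigma\Delta_x\eta)\psi_3-2\eta\psi_1\big).
\end{align*}
We write \eqref{weak} as
\begin{equation}\label{LN}
LU=N(U).
\end{equation}
Equations \eqref{kin} and \eqref{LN} generate a local semiflow near the origin of a Banach space $\cP$, defined in Section 4. This space contains every smooth pair $(\eta,w)$ such that $\eta$ has mean zero, $\nabla\cdot w=0$, and $w|_\Sigma=0$.

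\begin{assu}\label{assu}
The angle and the Reynolds number satisfy $0<\alpha\le\pi/2$ and $\R_c<\R<\pi\sqrt6$.
\end{assu}

Recall that an invariant probability measure is an SRB measure if it has a positive Lyapunov exponent and its conditional measures on unstable manifolds are absolutely continuous.

\begin{thm}\label{main}
Under Assumption \ref{assu} there is $\W_0$ with the following property. For every $\W\ge\W_0$ there is an open set of periods $(l_1,l_2)$, parametrized diffeomorphically by a rectangle of pairs $(\gamma,d)$, such that the following hold for every $\gamma$.

\medskip\noindent
I. Strange attractors

For a set of $d$ of positive Lebesgue measure there are a compact set $\mathcal A\subset\cP$ and a probability measure $\mathfrak m$ on $\mathcal A$, both invariant under the flow and under translations in $x$, and an open neighborhood $\mathcal U$ of $\mathcal A$ in $\cP$, with these properties.
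\begin{enumerate}
\item[(1)] Every solution starting in $\mathcal U$ is global and converges to $\mathcal A$.
\item[(2)] Modulo translations, $\mathcal A$ lies in a locally invariant three-dimensional manifold. On it $\mathfrak m$ induces an ergodic SRB measure with one positive, one zero, and one negative Lyapunov exponent. In particular, the flow on $\mathcal A$ has positive entropy.
\item[(3)] There is a six-dimensional subspace of $\cP$ such that each of its translates meeting $\mathcal U$ contains a set of initial data of positive Lebesgue measure for which
\[
\lim_{t\to\infty}\frac1t\int_0^t\Psi(U(s))\,ds=\int\Psi\,d\mathfrak m
\]
for all continuous translation-invariant functions $\Psi$ on $\cP$.
\end{enumerate}
II. Infinitely many stable waves

For a residual set of $d$ in a nonempty open interval there are infinitely many solutions, distinct modulo translations in $x$ and $t$, each of which is time-periodic in a suitable moving frame, is not a traveling wave, and is asymptotically stable in $\cP$ modulo these translations.
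\end{thm}

\noindent{\bf Remark 2.1.}
Assumption \ref{assu} can be met for every $\alpha\ge10^\circ$. On a vertical wall it allows all $\R\in(0,\pi\sqrt6)$. The upper bound is used only in Lemma \ref{coer}.

\medskip\noindent{\bf Remark 2.2.}
The periods are given by \eqref{choice} and are of order $\W^{1/2}$. On $\mathcal A$ the amplitude of the surface is of order $\W^{-1}$. Translations in $t$ and $x$ act differentiably on the manifold of Proposition \ref{red}. Together with regularity for the stationary Stokes problem, this shows that the solutions on $\mathcal A$ and those in II are classical.

\medskip\noindent{\bf Remark 2.3.}
No symmetry other than \eqref{per} is imposed on the data. The theorem does not address perturbations with other periods, or two-dimensional flows.

\section{Approximate equations}
For a wave vector $\xi$, let
\[
V_\xi=\{w\in H^1(0,1)^3\,|\,w(0)=0,\ i\xi\cdot w_h+w_3'=0\},
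\]
with norms $\|w\|_V^2=\|w'\|^2+k^2\|w\|^2$ and $\|w\|_\lambda^2=\|w\|_V^2+|\lambda|\|w\|^2$, $\lambda\in\mathbb C$. Note that $\la k\|w\|\lesssim\|w\|_V$. Replacing $\nabla_x$ by $i\xi$, put
\[
B_\lambda(w,\psi)=\R\big((\lambda+i\xi_1(\bar u-2))w+\bar u'w_3e_1,\psi\big)+2(Dw,D\psi).
\]
Clearly $|B_\lambda(w,\psi)|\lesssim\|w\|_\lambda\|\psi\|_\lambda$.

\begin{lem}\label{coer}
There is $c>0$ such that $\re B_\lambda(w,w)\ge c\|w\|_V^2+\R\re\lambda\,\|w\|^2$ on $V_\xi$.
\end{lem}

\noindent{\it Proof.}
Let $w_\parallel$ and $w_\perp$ be the components of $w_h$ along and across $\xi$. Put $m_1=\|w_3'\|=k\|w_\parallel\|$ and $m_2=\|w_\parallel'+ikw_3\|$. Then
\[
\mathcal D:=2\|Dw\|^2\ge4m_1^2+m_2^2+\|w_\perp'\|^2 .
\]
Poincar\'e's inequality $\|f\|\le\frac2\pi\|f'\|$, used twice, gives $\|w_\parallel\|\le\frac2\pi m_2+\frac4{\pi^2}km_1$. Multiplying by $\|w_\parallel\|$ we get $\|w_\parallel\|^2\le\frac4{\pi^2}(m_2^2+2m_1^2)$, and so $\|w_1\|^2\le\frac4{\pi^2}(\mathcal D-2m_1^2)$. From $|w_3(y)|^2\le ym_1^2$ we get $\|\bar u'w_3\|^2\le m_1^2/3$. Therefore
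\[
|(\bar u'w_3,w_1)|\le\frac2{\pi\sqrt3}\,m_1\sqrt{\mathcal D-2m_1^2}\le\frac{\mathcal D}{\pi\sqrt6}.
\]
Korn's inequality in the strip gives $\mathcal D\gtrsim\|w\|_V^2$ uniformly in $\xi$, and the lemma follows.\qquad$\square$

\medskip
Let $w^\lambda\in V_\xi$ solve $B_\lambda(w^\lambda,\psi)=2\overline{\psi_1(1)}-(g+\sigma k^2)\overline{\psi_3(1)}$. For $\xi\ne0$, the pair $(1,w^\lambda)e^{\lambda t+i\xi\cdot x}$ solves the linearized problem exactly when
\[
\mathscr D(\lambda,\xi):=\lambda-i\xi_1-w_3^\lambda(1)=0 .
\]
Put $\Lambda(\kappa)=\frac8{15}\R\kappa_1^2-\frac g3|\kappa|^2-\frac13|\kappa|^4$ and $\Lambda_\delta=\delta^2\Lambda(\xi/\delta)$. We need the classical long-wave expansion with a uniform remainder.

\begin{lem}\label{disp}
Fix $K$ and let $\delta$ be small. If $0<k\le K\delta^{2/3}$ and $|\lambda|\le Kk$, then
\begin{equation}\label{D1}
\mathscr D=\lambda-\Lambda_\delta+O\big(k(|\lambda|+k^2+\sigma k^4)\big).
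\end{equation}
If moreover $k\lesssim\delta$ and $|\lambda|\lesssim\delta^2$, then
\begin{equation}\label{D2}
\mathscr D=\lambda-\Lambda_\delta-i\xi_1\big(2k^2+\tfrac5{12}\R\lambda+\tfrac{15}{28}\R\Lambda_\delta\big)+O(\delta^4).
\end{equation}
\end{lem}

\noindent{\it Proof.}
Put $j=i\xi_1$ and $G=k^2(g+\sigma k^2)$. The function $v=w_3^\lambda$ solves the Orr--Sommerfeld problem
\begin{gather*}
v''''=2k^2v''-k^4v+\R\{(\lambda+j(\bar u-2))(v''-k^2v)+2jv\},\qquad v(0)=v'(0)=0,\\
v''+k^2v=-2j,\qquad v'''-3k^2v'-\R(\lambda-j)v'=G\qquad\mbox{at }y=1 .
\end{gather*}
It is linear in the data $(-2j,G)$, with coefficients analytic in $(\lambda,j,k^2)$ near the origin. Give weight $1$ to $j$ and weight $2$ to $\lambda,k^2,G$, and expand $v=v_1+v_2+\cdots$ by weight. With $z=1-y$,
\[
v_1=-jy^2,\qquad v_2''=-(G+2\R j^2)z+\tfrac23\R j^2z^3,\qquad v_2(1)=\int_0^1zv_2''\,dz=\Lambda_\delta .
\]
The remaining terms are $O(k(|\lambda|+k^2)+G(k+|\lambda|))$, which proves \eqref{D1}. Next,
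\begin{gather*}
v_3''''=-2j(2k^2+\R\lambda)+\R j\big((\bar u-2)v_2''+2v_2\big),\\
v_3''(1)=jk^2,\qquad v_3'''(1)=-2j(3k^2+\R\lambda)-\R jv_2'(1).
\end{gather*}
Integration by parts gives $v_3(1)=\frac16\int_0^1y^2(3-y)v_3''''\,dy+\frac12v_3''(1)-\frac13v_3'''(1)$, that is,
\[
v_3(1)=2jk^2+\tfrac5{12}\R j\lambda+\frac{\R j}6\int_0^1\big(3z+z^3-\tfrac9{10}z^5\big)v_2''\,dz .
\]
The last term equals $\frac{15}{28}\R j\Lambda_\delta$.\qquad$\square$

\medskip
We now choose the periods. Let $p_0^2=\frac85(\R-\R_c)$, so that $\Lambda(p_0,0)=0$. The positive root $r_0$ of $r^2+gr=\frac14p_0^2(p_0^2+g)$ lies in $(p_0^2/4,p_0^2/2]$. Hence $q_0=(r_0-p_0^2/4)^{1/2}$ is positive and $\Lambda(p_0/2,q_0)=0$. The Jacobian matrix of $(p,q)\mapsto(\Lambda(p,0),\Lambda(p/2,q))$ at $(p_0,q_0)$ is triangular and invertible. So for $\mu=(\gamma,d)$ in a compact subset of $(0,\infty)^2$ we can define $(p,q)=(p_0,q_0)+O(\delta)$ and the periods by
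\begin{equation}\label{choice}
\begin{gathered}
\Lambda(p,0)=\delta\nu\gamma,\qquad\Lambda(p/2,q)=-\delta\nu,\qquad\nu=p_0(p_0^2-r_0)/d,\\
l_1=2\pi/(\delta p),\qquad l_2=\pi/(\delta q).
\end{gathered}
\end{equation}
The admissible wave vectors are $\xi=\delta(mp/2,nq)$ with integers $m\equiv n$ (mod $2$). We call
\[
\xi^0=\delta(p,0),\qquad\xi^\pm=\delta(p/2,\pm q)
\]
and their negatives {\it critical}. The function $\Lambda$ decreases strictly in $|\kappa_2|$, and $3\Lambda(\kappa_1,0)=\kappa_1^2(p_0^2-\kappa_1^2)$. Consequently
\begin{equation}\label{gap}
\Lambda_\delta\le-c\sigma k^4\quad\mbox{for all noncritical admissible }\xi\ne0 .
\end{equation}
By \eqref{D2} and Rouch\'e's theorem, at a critical vector $\mathscr D$ has exactly one zero in $|\lambda|\le\delta^2$. These zeros are
\begin{equation}\label{eig}
\lambda_0=\delta^3(\nu\gamma+2ip_0^3)+O(\delta^4),\qquad\lambda_\pm=\delta^3(-\nu+ip_0r_0)+O(\delta^4).
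\end{equation}

The leading nonlinear term of the thin film expansion is $4\eta\partial_1\eta$. Formally retain only the critical modes and set
\begin{equation}\label{scale}
\hat\eta(\xi^0)=\frac{i\nu\delta^2}{2p_0}A,\qquad\hat\eta(\xi^\pm)=\frac{\nu\delta^2}{2\sqrt2\,p_0}B_\pm .
\end{equation}
In the time $\nu\delta^3t$, and with $\omega_1=p_0r_0/\nu$, this gives the three-wave system
\begin{equation}\label{3w}
\dot A=\big(\gamma+2i(\omega_1+d)\big)A-B_+B_-,\qquad\dot B_\pm=(-1+i\omega_1)B_\pm+A\overline{B_\mp}.
\end{equation}
We write it as $\dot a=\mathscr V_\mu(a)$, where $a=(A,B_+,B_-)\in\mathbb C^3$. It will be justified in Section 5.

\section{Uniform estimates}
We start with the resolvent problem: find $\eta\in\mathbb C$ and $w\in V_\xi$ such that, for all $\psi\in V_\xi$,
\begin{equation}\label{res}
\begin{gathered}
B_\lambda(w,\psi)+\eta\big((g+\sigma k^2)\overline{\psi_3(1)}-2\overline{\psi_1(1)}\big)=F(\psi),\\
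(\lambda-i\xi_1)\eta-w_3(1)=f .
\end{gathered}
\end{equation}
For $\xi=0$ we take $\eta=f=0$. Let $\|\cdot\|_{\lambda,*}$ be the norm dual to $\|\cdot\|_\lambda$, and put
\[
|U|_\lambda=\|w\|_\lambda+\la k^{1/2}(\la k+|\lambda|)|\eta| .
\]

\begin{lem}\label{resolvent}
There is $c_1\in(0,1)$ such that the following holds for small $\delta$. Let $\xi$ be admissible and $\re\lambda\ge-c_1\delta^2$. If $\xi$ is critical, assume also $|\lambda|\ge c_1\delta^2/2$. Then \eqref{res} has a unique solution, and
\[
|U|_\lambda\lesssim\delta^{-1}\|F\|_{\lambda,*}+\delta^{-2}\la k^{1/2}\la\lambda^{1/2}|f| .
\]
\end{lem}

\noindent{\it Proof.}
By Lemma \ref{coer} the problem reduces to a scalar equation for $\eta$, so it suffices to prove the estimate. The case $\xi=0$ follows by taking $\psi=w$. Let $\xi\ne0$, so that $k\gtrsim\delta$. On $V_\xi$ we have
\begin{equation}\label{trace}
\begin{gathered}
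\|w\|_{L^\infty}\lesssim\la k^{-1/2}\|w\|_V,\qquad|w_3(1)|\lesssim k\la k^{-3/2}\|w\|_V,\\
|w_3(1)|^2\le2k\|w\|^2 .
\end{gathered}
\end{equation}
Let $\chi_1$ be smooth, equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$. Define $\psi^0\in V_\xi$ by $\psi_3^0=\chi_1(1-\la k(1-y))$ and $\psi^0_h=i\xi k^{-2}\partial_y\psi^0_3$. Then $\psi^0(1)=e_3$ and $\|\psi^0\|_V\lesssim k^{-1}\la k^{3/2}$. Replacing $w$ by $w+f\psi^0$ reduces the claim to $f=0$. We abbreviate $\|F\|_{\lambda,*}$ to $\|F\|$ and let $K$ be a large constant.

\smallskip
{\it Case 1: $|\lambda|\ge Kk$ or $k\ge K\delta^{2/3}$.} We claim that, with $C$ independent of $K$,
\begin{equation}\label{eta}
\la k^{3/2}|\eta|\le CK^{-1}(\|w\|_V+\|F\|).
\end{equation}
If $|\lambda|\ge Kk$, this follows from the second equation in \eqref{res} and \eqref{trace}. Otherwise $\|\cdot\|_\lambda\le CK^{1/2}\|\cdot\|_V$, and the choice $\psi=\psi^0$ gives
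\[
\sigma k^3\la k^{-3/2}|\eta|\le CK(\|w\|_V+\|F\|).
\]
Since $\sigma k^3\la k^{-3}\ge K^3/8$, we again get \eqref{eta}.

Now take $\psi=w$. We have $\re(\eta\overline{w_3(1)})=\re\lambda\,|\eta|^2$ and $(g+\sigma k^2)\re\lambda\ge-C\la k^2$. Hence Lemma \ref{coer} and \eqref{eta} give, for large $K$,
\begin{equation}\label{en}
\|w\|_V^2\lesssim\|F\|\|w\|_\lambda+\|F\|^2 .
\end{equation}
If $|\lambda|\le K\delta^{-1}\la k^2$, then $\|w\|_\lambda^2\lesssim\delta^{-1}\|w\|_V^2$, and therefore $\|w\|_\lambda\lesssim\delta^{-1}\|F\|$. For larger $|\lambda|$, \eqref{trace} gives
\[
(g+\sigma k^2)|\eta||w_3(1)|\le C\delta^{-2}\la k^3|\lambda|^{-1}\|w\|^2\le CK^{-2}|\lambda|\|w\|^2 .
\]
The identity with $\psi=w$ then bounds $|\lambda|\|w\|^2$ by the right side of \eqref{en}, so $\|w\|_\lambda\lesssim\|F\|$. The bound on $\eta$ follows from \eqref{eta} and the second equation in \eqref{res}.

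\smallskip
{\it Case 2: $|\lambda|\le Kk$ and $k\le K\delta^{2/3}$.} Write $w=w^F+\eta w^\lambda$, where $B_\lambda(w^F,\cdot)=F$. Then $\|w^F\|_V\lesssim\|F\|$, $\|w^\lambda\|_V\lesssim1+\sigma k^3\lesssim1$, and
\[
|\mathscr D\eta|=|w_3^F(1)|\lesssim k\|F\| .
\]
If $c_1$ is small, then $|\lambda-\Lambda_\delta|\gtrsim|\lambda|+\sigma k^4$. This follows from \eqref{gap} for noncritical $\xi$, and from $\Lambda_\delta=O(\delta^3)$ for critical $\xi$. Since $k^2\lesssim\sigma k^4$, \eqref{D1} gives $|\mathscr D|\gtrsim\sigma k^4\gtrsim\delta k$. Thus $|\eta|\lesssim\delta^{-1}\|F\|$.\qquad$\square$

\medskip
With $\omega(\tau)=(\delta^2+|\tau|)^{3/8}$, define
\[
\|U\|_{\cX}=\sum_\xi\la k\big\|\omega\,|\hat U(\tau,\xi)|_{i\tau}\big\|_{L^2_\tau},\qquad
\|F\|_{\cY}=\sum_\xi\la k\big\|\omega\,\|\hat F(\tau,\xi)\|_{i\tau,*}\big\|_{L^2_\tau}.
\]
On a time interval we use the restriction norms. We write $H^s_{\rm sl}$ for Sobolev spaces in the slow time $\delta^2t$. Since $\|w\|_{i\tau}^2$ is comparable to $\|w\|_V^2+(\delta^2+|\tau|)\|w\|^2$, the norm of $\cY$ is, in each mode, comparable to
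\begin{equation}\label{sum}
\inf_{F=F_1+F_2}\Big(\delta^{-1/4}\|F_1\|_{H^{3/8}_{\rm sl}(V_\xi')}+\delta^{-5/4}\|F_2\|_{H^{-1/8}_{\rm sl}(L^2)}\Big).
\end{equation}
It follows that multiplication by indicators of time intervals, and by functions in $H^{7/8}_{\rm sl}$, is uniformly bounded on $\cY$. Multiplication by a fixed $C_0^\infty$ function of $\delta^2t$ is uniformly bounded on $\cX$.

\begin{lem}\label{nonlinear}
We have $N=N'+\sigma N''$, where $N'$ and $N''$ are analytic maps into $\cY$, uniformly bounded on a ball of the complexification of $\cX$ whose radius does not depend on $\delta$. Moreover,
\[
\|N'(U)\|_{\cY}\lesssim\|U\|_{\cX}^2,\qquad\|N''(U)\|_{\cY}\lesssim[U]^2\|U\|_{\cX},
\]
where $[U]\lesssim\|U\|_{\cX}$ is a seminorm such that $[U]\lesssim\delta\|U\|_{\cX}$ if $U$ contains only critical modes.
\end{lem}

\noindent{\it Proof.}
As $N$ is local in time, we may work on the whole line. Let $m=\omega\la\tau^{-3/8}$, and let $[a,s,p]$ be the space with norm $\sum_\xi\la k^s\|m\la\tau^a\|\hat f\|_{L^p_y}\|_{L^2_\tau}$. We claim that
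\begin{equation}\label{prod}
[a,s,p_1]\cdot[b,s,p_2]\subset[c,s,p]
\end{equation}
uniformly in $\delta$, provided that $s\ge0$, $\frac1p=\frac1{p_1}+\frac1{p_2}$, $a+b>0$, $c\le\min(a,b)$, and $c<a+b-\frac12$. Indeed, $m$ is subadditive, so it can be placed on one factor. Split the other factor at $|\tau|=1$. Its low part is bounded in $L^1_\tau$, because $\int_{-1}^1m^{-2}d\tau\lesssim1$. On its high part $m$ is comparable to $1$, and the product law $H^a\cdot H^b\subset H^c$ applies.

The definition of $\cX$ and the inequality $\|w\|_{L^\infty}^2\le2\|w\|\|w'\|$ give
\begin{gather*}
\theta,\nabla\theta\in[\tfrac78,1,\infty],\qquad\theta_t\in[\tfrac38,1,\infty],\qquad\nabla^2\theta\in[\tfrac38,1,2]\cap[\tfrac78,\tfrac12,2],\\
w\in[\tfrac78,1,2]\cap[\tfrac58,1,\infty],\qquad\nabla w\in[\tfrac38,1,2].
\end{gather*}
By \eqref{prod}, $[\frac78,1,\infty]$ is an algebra that acts on all these spaces and on $[-\frac18,1,2]$. Also, $\tilde u-\bar ue_1$ and $v-\bar ue_1$ have the properties listed for $w$. The inertial terms in \eqref{weak} therefore have the form $\int F\cdot\psi$ with $F\in[-\frac18,1,2]$. After subtracting their value at $U=0$, the viscous terms have the form $\int F:\nabla\psi$ with $F\in[\frac38,1,2]$, or $\int F\cdot\psi$ with $F\in[\frac38,\frac12,1]$. The last type contains the products $\nabla\tilde u\,\nabla^2\theta$. All three types belong to $\cY$, because
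\[
\la\tau^{1/2}\|\psi\|+\|\psi\|_V+\la k^{1/2}\|\psi\|_{L^\infty}\lesssim\|\psi\|_{i\tau}.
\]
Their nonlinear parts define $N'$. For the capillary term, put $G=((1+|\nabla_x\theta|^2)^{-1/2}-1)\nabla_x\theta$. Then
\[
-N''(U)(\psi)=\int_\Gamma G\cdot\nabla_x\psi_3=\int_\Omega\big(G_y\cdot\nabla_x\psi_3-(\nabla_x\cdot G)\,\partial_y\psi_3\big).
\]
Each term in the power series of $\nabla G$ contains one factor $\nabla^2\theta$ and at least two factors $\nabla_x\theta$. We take for $[U]$ the norm of $\nabla_x\theta$ in $[\frac78,1,\infty]$.\qquad$\square$

\medskip
We turn to the initial value problem on $I=[0,\delta^{-2}]$. Let $\cS$ be the space of $U\in\cX(I)$ satisfying \eqref{kin}, with the norm
\[
\|U\|_{\cS}=\|U\|_{\cX}+\delta^{-1}\|LU\|_{\cY}.
\]
Given $F\in\cY(I)$, extend it by zero and apply Lemma \ref{resolvent} on $\re\lambda=\delta^2$. By the Paley--Wiener theorem we obtain $\mathscr GF\in\cS$ with
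\begin{equation}\label{G}
L\mathscr GF=F,\qquad(\mathscr GF)(0)=0,\qquad\|\mathscr GF\|_{\cS}\lesssim\delta^{-1}\|F\|_{\cY}.
\end{equation}
Solutions of the linear problem are unique, by the energy estimate in each mode. We define
\[
\cP=\{U(0)\,|\,U\in\cS\},\qquad\|U(0)\|_{\cP}=\|U-\mathscr GLU\|_{\cX(I)} .
\]
Thus the norm of a datum is the norm of its linear evolution, and
\begin{equation}\label{iso}
U\mapsto(U(0),\delta^{-1}LU)\quad\mbox{is an isomorphism }\cS\to\cP\times\cY(I),
\end{equation}
with uniform bounds. Smooth data belong to $\cP$: keep $w$ constant and solve \eqref{kin}. The construction \eqref{G} works on any interval of length $O(\delta^{-2})$.

For $j\in\{0,+,-\}$, let $w^*_j\in V_{\xi^j}$ solve $B_{\lambda_j}(\psi,w_j^*)=\psi_3(1)$. Here $B_{\lambda_j}(w,\psi)$ differs from $(w_h',\psi_h')$ by a form of norm $O(\delta)$. Hence, in $H^1$,
\begin{equation}\label{ef}
w^{\lambda_j}=2ye_1+O(\delta),\qquad\overline{w_j^*}=\big(-\tfrac i2\bar u\,\xi^j,0\big)+O(\delta^2).
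\end{equation}
Put $b_j(U)=\hat\eta(\xi^j)+\R(\hat w(\xi^j),w_j^*)$. Testing with $w_j^*$, and using \eqref{kin} and $\mathscr D(\lambda_j,\xi^j)=0$, we find
\begin{equation}\label{b}
\frac d{dt}b_j(U)=\lambda_jb_j(U)+\widehat{LU}(\xi^j)(w_j^*).
\end{equation}
Define $a(U)\in\mathbb C^3$ by \eqref{scale} with $b_j(U)$ in place of $\hat\eta(\xi^j)$. Let $\mathsf Ea$ be the real combination of critical eigenfunctions with $a(\mathsf Ea)=a$, and let $\bm\lambda={\rm diag}(\lambda_0,\lambda_+,\lambda_-)$.

\begin{lem}\label{linear}
{\rm(i)} We have $\|\mathsf Ea\|_{\cP}\lesssim\delta^{7/4}|a|$ and $|a(U_0)|\lesssim\delta^{-7/4}\|U_0\|_{\cP}$. For $U\in\cS$,
\begin{equation}\label{aest}
\|a(U(t))-e^{t\bm\lambda}a(U(0))\|_{H^{7/8}_{\rm sl}(I)}\lesssim\delta^{-11/4}\|LU\|_{\cY}.
\end{equation}
{\rm(ii)} If $a(U_0)=0$, the linear evolution of $U_0$ satisfies $\|U(t)\|_{\cP}\lesssim e^{-c_1\delta^2t}\|U_0\|_{\cP}$ for $t\ge0$.

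\noindent
{\rm(iii)} The space $\cS$ embeds in $C(I;\cP)$, uniformly in $\delta$.
\end{lem}

\noindent{\it Proof.}
(i) A smooth function of $\delta^2t$ of size one, multiplied by a critical eigenfunction, has norm $O(\delta^{-1/4})$ in $\cX(I)$. This proves the first bound. For a linear solution, $b_j(U_0)$ is the mean of $e^{-\lambda_jt}b_j(U(t))$ over $I$. Since $\omega\ge\delta^{3/4}$, this mean is $O(\delta^{1/4}\|U\|_{\cX})$, which proves the second bound. By \eqref{sum} and $\|w_j^*\|_V\lesssim\delta$, the last term in \eqref{b} is $O(\delta^{5/4}\|LU\|_{\cY})$ in $H^{-1/8}_{\rm sl}$. Integration in $t$ and the normalization \eqref{scale} each contribute a factor $\delta^{-2}$, and \eqref{aest} follows.

(ii) Put $\chi=\chi_1(\delta^2t)$. Then $\chi U$ solves the linear problem with sources $F=\R\chi_t(w,\cdot)$ and $f=\chi_t\eta$. They are supported in the interior of $I$ and carry a factor $\delta^2$. Move the line of Laplace inversion to $\re\lambda=-c_1\delta^2$. By Lemma \ref{resolvent}, $\chi U$ is the sum of a function $U_1$ with $\|e^{c_1\delta^2t}U_1\|_{\cX(\mathbb R)}\lesssim\|U\|_{\cX(I)}$ and of the residues at the critical eigenvalues. The residues vanish, because $b_j(U(t))=0$ by \eqref{b}, while $b_j(1,w^{\lambda_j})=1+O(\delta)$. Now restrict $U=(1-\chi)U+U_1$ to $t+I$.

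(iii) Linear solutions are covered by (i) and (ii). The linear evolution of $(\mathscr GF)(t)$ is the restriction of $\mathscr G(1_{[0,t]}F)$ to $t+I$, and \eqref{G} bounds it. Continuity follows from that of translations in $\cX$ and of $t\mapsto1_{[0,t]}F$ in $\cY$.\qquad$\square$

\medskip
In particular, \eqref{iso}, \eqref{aest}, and (iii) hold on any interval of length $O(\delta^{-2})$.

Finally we consider the dependence on $\mu$ near a fixed $\mu_0$. Put $s_1=p(\mu)/p(\mu_0)$ and $s_2=q(\mu)/q(\mu_0)$, and change variables by
\[
(\tilde x_1,\tilde x_2,\tilde t)=(s_1x_1,s_2x_2,s_1t),\qquad w=(\tilde w_1,s_1s_2^{-1}\tilde w_2,s_1\tilde w_3).
\]
This makes the torus, the solenoidal condition, and \eqref{kin} independent of $\mu$, so we can use the spaces belonging to $\mu_0$. We drop the tildes; the factor $s_1=1+O(\delta)$ in the time will be absorbed by the error terms. All $\mu$-derivatives of $s_1$ and $s_2$ are $O(\delta)$, and therefore
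\begin{equation}\label{dmu}
\|\partial_\mu^nL_\mu U\|_{\cY}\lesssim\delta\|U\|_{\cS}\qquad(n\ge1).
\end{equation}
For the capillary term, note that in each mode it is a bounded multiple of $(g+\sigma k^2)\hat\eta\,\overline{\psi_3(1)}$. This functional is the difference between $L_{\mu_0}U$ and terms bounded by $\|U\|_{\cX}$.

By \eqref{dmu}, there is $c_2>0$ independent of $\delta$ such that \eqref{iso} holds for $L_\mu$ when $|\mu-\mu_0|\le c_2$, and the $\mu$-derivatives of the inverse are uniformly bounded. The quantities in \eqref{eig} and \eqref{ef} depend analytically on the wave vector. Thus these formulas, Lemma \ref{nonlinear}, and Lemma \ref{linear}(i) also hold after differentiation in $\mu$.

\section{Error estimate}
Fix $\mu_0$, a large number $M$, and an integer $n_0$. In this section every $O$-term is understood together with its derivatives in the initial coordinates and in $\mu$, up to any fixed order.

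We use coordinates $(a,z)\in\mathbb C^3\times\ker a_{\mu_0}$ on $\cP$, given by
\[
U=\mathsf E_\mu a+\delta^{7/4}\big(z-\mathsf E_\mu a_\mu(z)\big).
\]
The linear flow then has the form $(e^{t\bm\lambda}a,K_\mu(t)z)$. By Lemma \ref{linear}(ii) we can fix $T=C\delta^{-2}$ and reduce $c_2$ so that $\|K_\mu(T)\|\le\frac14$. Neither choice depends on $M$ or $n_0$.

Let $\chi_0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. On $[0,2T]$ consider
\begin{equation}\label{mod}
LU=\chi_0\big(|a(U(t))|/M\big)N(U).
\end{equation}
On a ball $\|U\|_{\cS}\le C\delta^{7/4}$, the cutoff is a smooth function of $\delta^{-7/4}U$ with values in $H^{7/8}_{\rm sl}$, with uniform bounds, by \eqref{aest}. By Lemma \ref{nonlinear} the right side of \eqref{mod} is
\[
O(\delta^{7/2}+\delta^{-2}\delta^{21/4})=O(\delta^{13/4})\quad\mbox{in }\cY .
\]
By \eqref{iso} and the contraction principle, for bounded $(a,z)$ there is a unique solution in such a ball, and
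\begin{equation}\label{near}
U=U_{\rm lin}+O(\delta^{9/4})\quad\mbox{in }\cS ,
\end{equation}
where $U_{\rm lin}$ is the linear solution with the same datum. Without the cutoff, the same argument gives the local semiflow of Section 2.

For $|a|\ge3M$ the solution of \eqref{mod} is linear. In this region we replace $\dot a=\bm\lambda a$ by $\dot a=\chi_0(|a|/4M)\bm\lambda a$. We obtain a semiflow $S_t$, defined for all $a$ and bounded $z$, which agrees with the Navier--Stokes flow as long as $|a|\le M$. It commutes with translations and with the reflection $x_2\mapsto-x_2$, and
\begin{equation}\label{St}
S_t(a,z)=(a,K_\mu(t)z)+O(\delta^{1/2}),\qquad0\le t\le2T .
\end{equation}

\begin{prop}\label{red}
For small $\delta$ and $|\mu-\mu_0|\le c_2$, the semiflow $S_t$ has an invariant graph $\mathcal M=\{z=h(a,\mu)\}$, which is also invariant under the symmetries, with $\|h\|_{C^{n_0}}\lesssim\delta^{1/2}$. Let $\phi_t$ be the induced flow on $\mathbb C^3$.

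\noindent{\rm(i)} There is a map $\Pi(a,z)=a+O_{C^1}(\delta^{1/2})$ on $\{\|z\|_{\cP}<1\}$ such that the orbit of $(a,z)$ approaches the orbit on $\mathcal M$ through $\Pi(a,z)$ exponentially and uniformly. The $a$-components of the two orbits differ by $O(\delta^{1/2})$ at all times.

\noindent{\rm(ii)} In an equivariant coordinate $b=a+O(\delta^{1/2})$, the flow $\phi_t$ is generated by a $C^{n_0}$ vector field, and
\[
\frac{db}{dt}=\nu\delta^3\big(\mathscr V_\mu(b)+O(\delta^{1/4})\big)\qquad(|b|\le M/2).
\]
The error is measured in $C^{n_0}$, jointly in $(b,\mu)$.
\end{prop}

\noindent{\it Proof.}
By \eqref{St}, $S_T$ maps the cylinder $\{\|z\|_{\cP}\le1\}$ into itself and is a small perturbation of $(a,K_\mu(T)z)$. The graph transform \cite{HPS} gives an $S_T$-invariant graph with $h=O(\delta^{1/2})$. It consists of the points that have an infinite backward orbit in the cylinder. By \eqref{St}, $S_t$ sends such an orbit to another one. Hence $\mathcal M$ is invariant under $S_t$. The same argument applies to the symmetries.

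(i) Put $(a_n,z_n)=S_{nT}(a,z)$ and $e_n=z_n-h(a_n)$. By invariance and the mean value theorem,
\[
e_{n+1}=K_1(a_n,z_n)e_n,\qquad a_{n+1}-\phi_T(a_n)=K_2(a_n,z_n)e_n ,
\]
where $\|K_1\|\le\frac13$ and $\|DK_1\|+\|K_2\|_{C^1}\lesssim\delta^{1/2}$. Moreover $\|DS_T\|\le1+o(1)$, and $\phi_{-T}$ tends to the identity in $C^2$ as $\delta\to0$. Hence $\|e_n\|_{C^1}\lesssim(2/5)^n$, and consecutive terms of the sequence $\phi_{-nT}(a_n)$ differ by $O(\delta^{1/2}2^{-n})$ in $C^1$. Its limit is the required $\Pi$.

(ii) Consider a solution on $\mathcal M$ with $|a|\le2M/3$ at $t=0$. The cutoff is inactive on $[0,T]$. By \eqref{near} and the bound on $h$,
\[
U=U^0+O(\delta^{9/4}),\qquad U^0=(\eta^0,w^0)=\mathsf Ee^{t\bm\lambda}a .
\]
In particular $[U]\lesssim\delta^{9/4}$. Let $N_2$ be the quadratic part of $N'$. Lemma \ref{nonlinear} gives
\begin{equation}\label{N2}
N(U)=N_2(U^0)+O(\delta^4)\quad\mbox{in }\cY .
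\end{equation}
By \eqref{aest}, the remainder changes $a(U(T))$ by $O(\delta^{5/4})$.

The term $N_2(U^0)$ involves finitely many modes, and we evaluate it pointwise in time. By \eqref{ef}, $w^0=2y\eta^0e_1+O(\delta^3)$, and also $\theta=y\eta^0+O(\delta^3)$. Every derivative in $x$ or $t$ gains at least a factor $\delta$, and so does the third component of a test function in $V_{\xi^j}$. Omitting such terms, \eqref{vw} gives $v=(1+3\eta^0)\bar ue_1$, and the viscous term in \eqref{weak} becomes
\[
\int_\Omega(1+\eta^0)^{-3}(1+3\eta^0)\,\bar u'\,\partial_y\psi_1 .
\]
Its quadratic part is $-3\int_\Omega(\eta^0)^2\bar u'\partial_y\psi_1$. All inertial terms are among those omitted. Since $\int_0^1\bar u'^2dy=\frac43$, \eqref{ef} yields
\[
\widehat{N_2(U^0)}(\xi^j)(w_j^*)=-2i\xi^j_1\,\widehat{(\eta^0)^2}(\xi^j)+O(\delta^6).
\]
The coefficient $\widehat{(\eta^0)^2}$ equals $2\hat\eta^0(\xi^+)\hat\eta^0(\xi^-)$ at $\xi^0$ and $2\hat\eta^0(\xi^0)\overline{\hat\eta^0(\xi^\mp)}$ at $\xi^\pm$. Integrating \eqref{b} and using \eqref{eig} and \eqref{scale}, we obtain
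\begin{equation}\label{phiT}
\phi_T(a)-a=T\nu\delta^3\big(\mathscr V_\mu(a)+O(\delta^{1/4})\big).
\end{equation}
Finally, put $b=T^{-1}\int_0^T\phi_t(a)\,dt$. By \eqref{St} this is an equivariant change of coordinates with $b=a+O(\delta^{1/2})$. Along an orbit we have exactly $db/dt=(\phi_T(a)-a)/T$. Now (ii) follows from \eqref{phiT}.\qquad$\square$

\section{Homoclinic tangency}
Translations rotate the phases of $B_+$ and $B_-$ independently, and rotate that of $A$ by the sum. Where $B_+B_-\ne0$, coordinates on the quotient are given by
\[
X+i(d+Y)=\frac{A\overline{B_+B_-}}{|B_+B_-|},\qquad Z=|B_+B_-|,\qquad\Upsilon=|B_+|^2-|B_-|^2 .
\]
In this section $t$ denotes the time of \eqref{3w}. That system gives $\dot\Upsilon=-2\Upsilon$ and, on $\Upsilon=0$,
\begin{equation}\label{xyz}
\dot X=\gamma X-Z+2Y(Y+d),\qquad\dot Y=\gamma(d+Y)-2XY,\qquad\dot Z=2(X-1)Z .
\end{equation}
On the section $\{X=1,\ Z>c\}$, with $c>0$ small and fixed, we use coordinates $(\rho,\zeta)$ defined by $Z=\rho^2$, $\rho>0$, and $Y=\gamma\zeta$. The first return map $\cT$ is an injective local diffeomorphism. To describe its limit as $\gamma\to0$, put
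\[
\Phi_d(x)=\int_0^x\frac{s(s-1)}{s^2+d^2}\,ds=x-d\arctan\frac xd-\frac12\log\Big(1+\frac{x^2}{d^2}\Big).
\]
Define $f_d(\rho)>0$ for $0<\rho<2$, and $H_d(\rho)$ for $\rho>0$, by
\[
\Phi_d(1+f_d(\rho))=\Phi_d(|1-\rho|),\qquad H_d(\rho)=\frac d\rho\int_{-\infty}^0e^{2\varphi/\rho}\sech^2\varphi\,d\varphi .
\]
The map $f_d$ increases on $(0,1]$ and satisfies $f_d(2-\rho)=f_d(\rho)$. Its maximum is $c(d)=f_d(1)$.

\begin{lem}\label{oned}
There are $\bar d>0$ and $n\ge1$ with the following properties. For $d$ near $\bar d$, the map $f_d$ has a repelling fixed point $\rho_0(d)$, and $1$ has a backward orbit in $(1,2)$ that converges to $\rho_0(d)$. At $d=\bar d$ the points $f_d^j(c(d))$, $0\le j\le n$, lie in $(0,2)\setminus\{1\}$, and $f_d^n(c(d))-\rho_0(d)$ has a simple zero.
\end{lem}

\noindent{\it Proof.}
We have $\Phi_{1/6}(3)<0<\Phi_{1/4}(3)$, so $c(d_1)=2$ for some $d_1\in(\frac16,\frac14)$. On $(0,1+c(d))$ the function $\Phi_d'$ has integral zero and changes sign once, from negative to positive. Differentiation in $d$ multiplies it by the increasing function $-2d/(s^2+d^2)$. Hence $(\partial_d\Phi_d)(1+c(d))>0$, and $c'(d)<0$.

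We check some strict inequalities at $d=d_1$; they persist nearby. Since $\Phi_d'>\frac12$ on $[\frac52,3]$,
\[
\Phi_d(\tfrac52)<-\tfrac14<-\tfrac1{200d^2}\le\Phi_d(\tfrac1{10}).
\]
Since $\Phi_d'(s)$ is the product of $1-1/s$ and the increasing function $s^2/(s^2+d^2)$,
\[
\Phi_d(2)-\Phi_d(\tfrac12)\ge(\tfrac32-\log4)/(1+d^2)>0 .
\]
Thus $f_d(\frac{11}{10})>\frac32$ and $f_d(\frac32)<1$. Also $|\Phi_d'|>\frac23$ on $[\frac1{10},\frac12]$, because $3s-5s^2\ge\frac14>2d^2$ there, while $0\le\Phi_d'<\frac23$ on $[1,3]$. So $f_d'<-1$ on $[\frac{11}{10},\frac32]$. The corresponding inverse branch is a contraction of $[1,\frac32]$ into $[\frac{11}{10},\frac32]$. This gives $\rho_0$ and the backward orbit.

Next, the derivative of $\Phi_d(1+\rho)-\Phi_d(1-\rho)$ has the sign of $\rho^2+d^2-1$. This function vanishes at $0$ and equals $\Phi_d(2)<0$ at $1$. Hence it is negative on $(0,1]$, and $f_d(\rho)>\rho$ there. By the Morse lemma, $f_d$ extends analytically to $\rho=0$, with
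\[
f_d(\rho)=\rho+\beta(d)\rho^2+O(\rho^3),\qquad\beta(d)=\frac{2(1-d^2)}{3(1+d^2)}>0 .
\]
For $n\ge1$ let $\rho_n(d)\in(0,1)$ be the preimage of $\rho_{n-1}(d)$. Then $\rho_n$ decreases to $0$, uniformly near $d_1$. For $m_n=1/\rho_n$ we have
\[
m_{n+1}=m_n+\beta+O(m_n^{-1}),\qquad\partial_dm_{n+1}=(1+O(m_n^{-2}))\,\partial_dm_n+O(1).
\]
Therefore $m_n\gtrsim n$ and $\partial_dm_n=O(n)$, so $\rho_n\to0$ in $C^1$. For large $n$, the function $c(d)+\rho_n(d)-2$ then has a simple zero $\bar d$ near $d_1$. Finally, $f_d^n(2-\rho_n)=\rho_0$, and $f_d^n$ has nonzero derivative at $2-\rho_n$.\qquad$\square$

\medskip
Put $\ell=\log(1/\gamma)$ and $r=\gamma^{2/5}$, and write $\tO(\epsilon)$ for $O(\epsilon\ell^C)$ with some constant $C$. We estimate $\cT$ for complex data, so that its derivatives are controlled by Cauchy's inequalities.

\begin{lem}\label{return}
Let $(\rho_*,\zeta_*,d_*)$ range over a compact subset of $(0,2)\times(0,\infty)^2$ on which either $\rho_*=1$ throughout or $\rho_*\ne1$ throughout. Put $x_0=1-\rho$ if $\rho_*\le1$, and $x_0=\rho-1$ otherwise. Let $f^*(\rho,d)$ be the analytic solution of $\Phi_d(1+f^*)=\Phi_d(x_0)$ near $f_{d_*}(\rho_*)$. For small $\gamma$, the map $\cT$ extends holomorphically in $(\rho,\zeta,d)$ to the polydisc of radius $r$ about $(\rho_*,\zeta_*,d_*)$, and there
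\[
\cT=(f^*,H_d(f^*))+\tO(\gamma).
\]
\end{lem}

\noindent{\it Proof.}
Put $E=X^2+(d+Y)^2$ and $e=E-d^2$. Then
\begin{equation}\label{e}
\dot e=2\gamma E-2XZ,\qquad\dot X=e-X^2+Y^2+\gamma X-Z .
\end{equation}
We also use the variables defined by $X=1-\varrho\tanh\varphi$ and $Z=\varrho^2\sech^2\varphi$. With $F=\gamma X+2Y(Y+d)$, they satisfy
\begin{equation}\label{burst}
\dot\varrho=-F\tanh\varphi,\qquad\dot\varphi=\varrho-F/\varrho .
\end{equation}
Initially $(\varrho,\varphi)=(\rho,0)$. In this proof the exponential function is written $\exp$.

\smallskip
{\it Step 1: leaving the section.} We claim that at $t_1=C_1\ell$, with $C_1$ large,
\begin{equation}\label{s1}
\begin{gathered}
X=x_0+\tO(\gamma),\qquad Y=\tO(\gamma),\qquad e=x_0^2+\tO(\gamma),\\
\log Z=O(\ell),\qquad|Z|\le\gamma^3,
\end{gathered}
\end{equation}
and that $Y=O(\gamma)$ if $\rho_*\ne1$.

Let $\rho_*\le1$. As long as $|\varrho-\rho|+|\varphi-\rho t|\le r$, we have $\re X\ge1-\rho_*-O(r\ell)$. Hence $Y=O(\gamma\ell)$, and $Y=O(\gamma)$ if $\rho_*<1$. Then \eqref{burst} improves the assumed bound to $\tO(\gamma)$, which proves the claim.

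Let $\kappa=\rho_*-1\in(0,1)$. Define $t_0$ by $\gamma\exp(2\kappa t_0)=\epsilon$, where $\epsilon$ is a small constant. Put $X_*=1-\rho_*\tanh\rho_*t$, and let $Y_*>0$ solve $\dot Y_*=d_*-2X_*Y_*$, $Y_*(0)=\zeta_*$. Then $Y_*\exp(-2\kappa t)$ tends to a limit $c_*>0$; let $C_0$ be twice its supremum. As long as $t\le t_0$ and $|Y|\le C_0\gamma\exp(2\kappa t)$, \eqref{burst} gives
\begin{equation}\label{s1b}
|\varrho-\rho|+|\varphi-\rho t|\lesssim\gamma\exp(2\kappa t),\qquad\int_0^t|X-X_*|\,dt\lesssim\epsilon .
\end{equation}
Both terms in the variation of constants formula for $Y_*$ are positive. Comparison with that for $Y$ therefore gives $Y=\gamma Y_*(1+O(\epsilon))$. This closes the estimate up to $t_0$, where
\[
Y=c_*\epsilon(1+O(\epsilon)),\qquad X=-\kappa+O(\epsilon),\qquad Z=O(\gamma^2).
\]
The last bound holds because $\rho_*>2\kappa$. By \eqref{s1b}, $XZ$ differs from its value along $(\varrho,\varphi)=(\rho,\rho t)$ by $O(\gamma\exp(-2t))$. Along that curve, $-2\int_0^\infty XZ\,dt=x_0^2-1$. So \eqref{e} gives $e(t_0)=x_0^2+\tO(\gamma)$.

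For $\gamma=Z=0$, the arc $\{e=\kappa^2,\ Y>0\}$ is an orbit from $(X,Y)=(-\kappa,0)$ to $(\kappa,0)$. It extends analytically to a strip in complex time. Since $\arg Y(t_0)=O(\epsilon)$, our solution at $t_0$ is within $o(1)$ of a point of this orbit whose time has imaginary part $O(\epsilon)$. After a bounded time it therefore reaches a small neighborhood of $(\kappa,0)$, and $\re X\le(1+\kappa)/2$ on the way. From then on $X^2=e-2dY-Y^2$ keeps $X$ near $\kappa$, and $Y$ decays exponentially to $O(\gamma)$. Throughout $[t_0,t_1]$, $Z$ decays exponentially and $e$ changes by $O(\gamma\ell)$. This proves \eqref{s1}.

\smallskip
{\it Step 2: the turning point.} Put
\[
h=\sqrt e,\qquad V=X-h,\qquad Q=\tfrac\gamma2\log Z-\Phi_d(h).
\]
We claim that at some time $t_2\ge t_1$,
\begin{equation}\label{s2}
Q=-\Phi_d(x_0)+\tO(\gamma),\quad|Z|\le\gamma^3,\quad|V|\le C_2\gamma|h|^{-2},\quad\arg h=o(1),
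\end{equation}
with $\gamma|h|^{-3}$ as small as we wish and $C_2$ independent of this choice. If $\rho_*\ne1$ we take $t_2=t_1$.

If $\rho_*=1$, put $X=\gamma^{1/3}x$ and $t=t_1+\gamma^{-1/3}s$. Note that $r=o(\gamma^{1/3})$. For bounded $s$ and $x$, \eqref{e} gives $e=\gamma^{2/3}(2d_*^2s+o(1))$, $Y=O(\gamma^{2/3})$, and
\[
\frac{dx}{ds}=2d_*^2s-x^2+o(1),\qquad x(0)=o(1).
\]
The limit solution satisfies $0\le x\le\bar h:=(2d_*^2s)^{1/2}$ and $(\bar h-x)'\le\bar h'-\bar h(\bar h-x)$. Hence $\bar h-x=O(1/s)$. Let $t_2$ correspond to a large fixed $s$. This gives the last three statements in \eqref{s2}. For the first, note that
\begin{gather*}
\log Z=-2(t_2-t_1)+O(\ell),\qquad\log E=\log(d^2+x_0^2)+2\gamma(t_2-t_1)+\tO(\gamma),\\
\Phi_d(h)=-\tfrac12\log(E/d^2)+O(|h|^3).
\end{gather*}

\smallskip
{\it Step 3: slow passage.} We use $h$ as the independent variable, along the ray from $h(t_2)$ through $x_1=1+f^*$, and continue as long as $|Z|\le\gamma^2$. Then $dt=h\,dh/(\gamma E-XZ)$ has argument $o(1)$. While $|V|\le|h|$ and $Y$ is small, the identity $2dY+Y^2=-(2h+V)V$ and \eqref{e} give
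\[
\dot V=-2hV\big(1+O(|V/h|)\big)+O(\gamma/|h|).
\]
On the boundary of the region $|V|\le C_3\gamma|h|^{-2}$, therefore, $|V|$ decreases at a rate of at least $(C_3-C)\gamma/|h|$ with respect to $|dt|$. The boundary itself moves at the rate $O(C_3\gamma^2|h|^{-4})$. Choose first $C_3\ge C_2$ large, and then $\gamma|h(t_2)|^{-3}$ small. The region is then invariant. Since $\dot Q=\gamma V+(h-1)XZ/E$, the change of $Q$ is $O(\gamma\int|dh/h|)=O(\gamma\ell)$. Thus
\[
\tfrac\gamma2\log Z=\Phi_d(h)-\Phi_d(x_1)+\tO(\gamma).
\]
By \eqref{xyz}, $|Z|$ decreases until $\re h$ is close to $1$. After that, the last formula shows that $|Z|$ first returns to $\gamma^2$ at a point where $h=x_1+\tO(\gamma)$. It does so transversally, since $\re X>1$ there. At this point $Y=O(\gamma)$ and $\im\log Z=\tO(1)$.

Next we move $\log Z$ vertically to the real value $2\log\gamma$. On this path $dt=d\log Z/(2(X-1))$. Its length is $\tO(1)$, and $\re(X\,dt)=O(r)|dt|$. Hence we arrive at
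\[
Z=\gamma^2,\qquad Y=\tO(\gamma),\qquad X=1+f^*+\tO(\gamma).
\]

\smallskip
{\it Step 4: return to the section.} Now $\varrho=f^*+\tO(\gamma)$, $\re\varphi=-\ell+O(1)$, and $\im\varphi=O(r)$. We use $\varphi$ as the independent variable along the segment to $0$. Here $\re X\ge1-o(1)$, so $Y=\tO(\gamma)$ and, by \eqref{burst}, $\varrho=f^*+\tO(\gamma)$. With $m(\varphi)=\exp(2\varphi/f^*)\sech^2\varphi$, we get
\[
\frac d{d\varphi}(mY)=m\Big(\frac{\gamma d}{f^*}+\tO(\gamma^2)\Big).
\]
Initially $m=O(\gamma^2)$. So at $\varphi=0$ we have $Y=\gamma H_d(f^*)+\tO(\gamma^2)$.

The whole time path depends continuously on the data and ends transversally on $X=1$. Its endpoint is therefore holomorphic in the data. For real data the path is real and gives the first return.\qquad$\square$

\begin{prop}\label{tangency}
For every sufficiently small $\gamma>0$, the map $\cT$ has a saddle fixed point with $|\det D\cT|<1$ for $d$ near $\bar d$. At some $d=d(\gamma)$ this saddle has a quadratic homoclinic tangency, which unfolds with nonzero speed as $d$ varies.
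\end{prop}

\noindent{\it Proof.}
By Lemma \ref{return} and Cauchy's inequalities, the derivatives of order $j$ of $\cT-(f^*,H_d(f^*))$ are $\tO(\gamma r^{-j})$ on the polydisc of radius $r/2$. Since $\gamma r^{-2}=\gamma^{1/5}$, away from $\rho=1$ we have
\[
\cT\to(f_d(\rho),H_d(f_d(\rho)))\quad\mbox{in }C^2,\mbox{ jointly in }(\rho,\zeta,d).
\]
The limit map has a fixed point over $\rho_0$, with eigenvalues $f_d'(\rho_0)$ and $0$. Local invariant manifolds depend continuously on the map, whether or not it is invertible. Hence $\cT$ has a dissipative saddle whose local stable manifold converges to $\{\rho=\rho_0(d)\}$. Following the backward orbit of Lemma \ref{oned} forward, we see that its unstable manifold contains a graph $\zeta=u(\rho,d)$ over a fixed neighborhood of $\rho=1$, with $u\to H_d$. Both convergences are in $C^2$, jointly with $d$.

Near the point $(c(\bar d),H_{\bar d}(c(\bar d)))$, let $K(\rho,\zeta,d)$ be the signed distance in the $\rho$ direction from the local stable manifold to $\cT^n(\rho,\zeta)$. Then $K\to f_d^n(\rho)-\rho_0(d)$ in $C^2$. For $|\rho-1|\le r/2$ put
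\[
\Delta(\rho,d)=K\big(\cT(\rho,u(\rho,d)),d\big).
\]
Its difference from $f_d^n(f^*(\rho,d))-\rho_0(d)$ tends to zero in $C^2$. At $\rho=1$ we have
\[
\partial_\rho f^*=0,\qquad\partial_\rho^2f^*=\Phi_d''(0)/\Phi_d'(1+c(d))<0 .
\]
So $\partial_\rho^2\Delta$ is bounded away from zero, and $\partial_\rho\Delta(1,d)=\tO(\gamma/r)=o(r)$. It follows that $\Delta(\cdot,d)$ has exactly one critical point in the interval, and that it is nondegenerate. The critical value converges in $C^1$ to $f_d^n(c(d))-\rho_0(d)$. By Lemma \ref{oned} it has a simple zero near $\bar d$.\qquad$\square$

\medskip
We use the following known results. Part (a) is the rescaling lemma of Gonchenko, Shilnikov, and Turaev \cite{GST}; see also \cite{PT}. Part (b) is Berger's theorem \cite{Berger}, which continues work of Benedicks and Carleson, Mora and Viana, and Benedicks and Young. Part (c) is due to Newhouse \cite{Newhouse} and Robinson \cite{Robinson}.

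\begin{prop}\label{known}
Let $\cT_d$ be a $C^{10}$ family of surface diffeomorphisms that unfolds at $d_0$, with nonzero speed, a quadratic homoclinic tangency of a saddle with $|\det D\cT_{d_0}|<1$.
\begin{enumerate}
\item[(a)] For every $\epsilon>0$ there are an iterate of $\cT_d$ and a change of coordinates and parameter, with $|d-d_0|<\epsilon$, in which this iterate is $\epsilon$-close in $C^2([-4,4]^3)$ to $(x,y,s)\mapsto(x^2+s,0)$.
\item[(b)] There are $s_0>-2$ close to $-2$ and $\epsilon_0>0$ such that, if $\|\mathsf B\|_{C^2}<\epsilon_0$, the map $(x^2+s,0)+\mathsf B(x,y,s)$ has an ergodic, hyperbolic, physical SRB measure for a set of $s\in[-2,s_0]$ of relative measure greater than $\frac12$.
\item[(c)] Arbitrarily close to $d_0$ there is an open interval in which a residual set of $d$ gives infinitely many hyperbolic periodic sinks.
\end{enumerate}
Parts (a) and (c) involve only a neighborhood of the closure of the orbit of tangency.
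\end{prop}

\noindent{\it Proof of Theorem \ref{main}.}
Fix a small $\gamma_0$ and let $\mu_0=(\gamma_0,d(\gamma_0))$ be given by Proposition \ref{tangency}. Apply Proposition \ref{known}(a) to \eqref{xyz}, with $\epsilon$ much smaller than $\epsilon_0$, $s_0+2$, and $c_2$. The orbit segments involved in the tangency and in this iterate lie in a compact subset of $\{B_+B_-\ne0\}$. Choose $M$ so that this set is contained in $\{|a|<M/4\}$, and apply Proposition \ref{red} with $n_0=10$.

The flow on $\mathcal M$ descends to the coordinates $(X,Y,Z,\Upsilon)$. The reflection changes the sign of $\Upsilon$. Hence $\{\Upsilon=0\}$ is exactly invariant, and $\dot\Upsilon=(-2+O(\delta^{1/4}))\Upsilon$ on the compact set in question. On $\{\Upsilon=0\}$ the return map converges to $\cT$ in $C^{10}$, jointly with $\mu$, as $\delta\to0$.

Both the conclusion of (a) and the existence of a quadratic tangency unfolding with nonzero speed are open conditions. They therefore hold for the return map of the Navier--Stokes flow, for all $\gamma$ in a fixed interval about $\gamma_0$ and all small $\delta$. This determines $\W_0$. The periods are given by \eqref{choice}.

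\smallskip
{\it Part I.} Extend the remainder in (a) by a cutoff outside $[-3,3]^3$ and apply (b). Discarding the lowest quarter of $[-2,s_0]$ leaves a set of parameters of positive measure. For such $s$, the positive fixed point $\beta_s$ of $x^2+s$ exceeds $|s|$. Take $\beta'\in(|s|,\beta_s)$ close to $\beta_s$. If $\epsilon$ is small, the rectangle $\mathcal R=[-\beta',\beta']\times[-1,1]$ is mapped into its interior. The only invariant probability measure of the extended map that gives no mass to $\mathcal R$ is the point mass at the saddle near $(\beta_s,0)$. So the SRB measure is carried by $\mathcal R$, where the extended map is the true one.

Let $\mathcal A\subset\mathcal M$ be the union of all translates of the orbits through the maximal invariant set of $\mathcal R$. Let $\mathfrak m$ be the normalized suspension of the SRB measure, lifted with Haar measure on the translations. Since $\Upsilon$ is contracted, $\mathcal A$ attracts a forward invariant open neighborhood $\mathcal N$ in $\mathcal M$, on which $|a|<M/3$. Put
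\[
\mathcal U=\{(a,z)\,|\,\|z\|_{\cP}<1,\ \Pi(a,z)\in\mathcal N\}.
\]
By Proposition \ref{red}(i), orbits starting in $\mathcal U$ converge to $\mathcal A$ and satisfy $|a|<M$ at all times. They are therefore global solutions of \eqref{ns}. This proves (1).

Statement (2) follows from (b). Positivity of the entropy follows from the entropy formula for SRB measures \cite{LS}.

For (3), regard the SRB measure as a measure for the return map on the three-dimensional section that includes $\Upsilon$. The additional Lyapunov exponent is negative and the unstable manifolds are unchanged. So the measure is still an ergodic SRB measure without zero exponents, and its basin has positive volume by the theorem of Pugh and Shub \cite{PS}. By Fubini's theorem, the limit in (3) holds on a subset of $\mathcal N$ of positive six-dimensional measure. For each fixed $z$, the map $\Pi(\cdot,z)$ is a $C^1$ diffeomorphism of $\mathbb C^3$, and passing from $(a,z)$ to $\Pi(a,z)$ preserves time averages. This proves (3) for the subspace $\mathsf E\,\mathbb C^3$.

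\smallskip
{\it Part II.} Apply (c). Each sink gives a periodic orbit of the flow modulo translations, which is not an equilibrium. Its lift repeats after a fixed time up to a translation, so it is periodic in a uniformly moving frame. It is stable within $\{\Upsilon=0\}$ because it is a sink, in the direction of $\Upsilon$ by the contraction above, and transversally to $\mathcal M$ by the estimates in the proof of Proposition \ref{red}(i).\qquad$\square$

\end{document}
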